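\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Almost linear torsion bounds for elliptic curves over number fields with many small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an elliptic curve over a number field $K$ of degree $d$ has $O(d^{1+\eps})$ torsion points, provided $K$ has many small primes of degree one. Assuming GRH, we show that only $O((\log 3|D_K|)^{1+\eps})$ torsion groups occur over an arbitrary number field $K$.
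\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$ and discriminant $D_K$, and let $E/K$ be an elliptic curve. The group $E(K)_{tors}$ is finite and has the form $C_M\oplus C_N$ with $M\mid N$. We use the following notation.
\begin{enumerate}
\item $\Phi(K)$ is the set of groups $E(K)_{tors}$, up to isomorphism, as $E$ varies over the elliptic curves over $K$.
\item $\Phi(d)$ is the union of the sets $\Phi(K)$ with $[K:\Q]=d$, and $\Phi_\Q(d)$ is the part of it that comes from curves defined over $\Q$.
\item $\pi_1(K,R)$ is the number of rational primes $\ell\le R$ for which $K$ has a prime ideal of norm $\ell$.
\end{enumerate}

The classification of these groups began with Mazur \cite{Maz} and has now reached degree six. For $\Phi_\Q(6)$ see Gu\v{z}vi\'c \cite{Guz} and Ad\v{z}aga and Gu\v{z}vi\'c \cite{AG}, and for $\Phi(5)$ and $\Phi(6)$ see Najman \cite{Naj5}, \cite{Naj6}. Every $\Phi(d)$ is finite by Merel \cite{Mer}, but the explicit bounds of Oesterl\'e and Parent \cite{Par99} for the prime powers that occur are exponential in $d$.

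Hindry and Silverman \cite{HS} asked whether in fact $\#E(K)_{tors}\ll d\log\log d$, and obtained the bound $d\log d$ when $j(E)$ is integral. Clark and Pollack \cite{CP1} showed that $d\log\log d$ is the true upper order for CM curves. Polynomial bounds for $j(E)\in\Q$ are due to Clark and Pollack \cite{CP2} and Bourdon \cite{Bou}. Derickx and Stoll \cite{DS} deduced a linear bound for torsion primes from conjectures on the analytic ranks of newforms.

Our main result gives the expected exponent of $d$ with no condition on $E$.

\begin{theorem}\label{main}
For every $\eps>0$ there are $\delta>0$ and $c>0$ with the following property. Let $K$ be a number field of degree $d$, and let $B\ge d$ be such that $\pi_1(K,R)\ge R^{1-\delta}$ for all $R\ge B^2$. Then every elliptic curve $E/K$ satisfies
\[ \#E(K)_{tors}\le c\,B^{1+\eps}. \]
\end{theorem}

The hypothesis asks for one prime of degree one above each of many rational primes. It does not restrict the other primes above them, or the discriminant. For example, it holds with $B\ll d$ for $\Q(\sqrt[d]{a})$, uniformly in $a\in\Q$, if $d$ is a power of an odd prime $p$, since every $\ell\not\equiv0,1\pmod p$ is then counted. For an arbitrary field we prove the following.

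\begin{theorem}\label{grh}
Let $K$ be a number field of degree $d$ whose zeta function satisfies GRH, and put $L=\log(3|D_K|)$. With at most $O(d\log^2 (2L))$ exceptions, the integers that are orders of torsion points on elliptic curves over $K$ are $O_\eps(L^{1+\eps})$. Moreover
\[ \#\Phi(K)\ll_\eps L^{1+\eps}. \]
\end{theorem}

In particular $\#\Phi(K)\le d^{1+o(1)}$ if the root discriminant of $K$ is at most $\exp(d^{o(1)})$. A proof of GRH has been announced (see \cite[\S1.3]{Yap}), but we keep it as a hypothesis. Both results follow from an unconditional theorem about arbitrary fields.

\begin{theorem}\label{height}
Let $\eps>0$ and $N\ge N_0(\eps)$. Let $E$ be an elliptic curve with a point of order $N$ over a number field $K$ of degree $d\le N^{1-\eps}$. Then
\[ h(j(E))\ll N^2\log N\qquad\text{and}\qquad \sum_{\p\ \mathrm{bad}}\log\Nm\p\ll_\eps d\,N^{1+\eps}, \]
where $h$ is the absolute logarithmic height and the sum is over the primes of bad reduction of $E$.
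\end{theorem}

We expect Theorem \ref{main} to hold with $B=d$ for every $K$, and we do not prove this. The last paragraph of the paper explains what is missing.

The formal immersion method needs all conjugates of a point of $X_1(N)$ to reduce to cusps at one prime. We use heights instead. Kato's theorem gives a relation in the Jacobian between the Hecke translates of the conjugates. For a point of large height, this relation forces pairs of conjugates to be very close to Hecke curves on $X_1(N)\times X_1(N)$. We rule this out by Siegel's lemma, using all diamond translates of these pairs at once.

The closest earlier work is that of Parent \cite{Par18}, who used the winding quotient to bound the heights of quadratic points on $X_0(p)$, assuming a conjecture of Brumer. Auxiliary sections on the square of a curve go back to Vojta \cite{Voj}. Replacing a zero estimate by a group of symmetries is in the spirit of the equivariant Thue--Siegel principle \cite{BPV}. Lemma \ref{modular} adapts an idea of Clozel and Ullmo \cite{CU}, with gonality used as in \cite{DS}.

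\section{Notation and auxiliary results}

Throughout, $N$ is large, and implied constants depend at most on $\eps$ and on a parameter $\eta$ introduced below. We write $X$ for the model of $X_1(N)$ over $\Q$ that classifies embeddings $\mu_N\hookrightarrow E$, so that the cusp $\infty$ and $q$-expansions are rational. Its complex points are written $(E,P)$. Let $J$ be its Jacobian, $g$ its genus and $\mu$ the degree of $j:X\to\mathbb P^1$. Then $g\asymp\mu\asymp N^2$. There are $O(N^{1+\eps})$ cusps and no elliptic points.

\begin{theorem}[Manin, Drinfeld \cite{Dri}]\label{MD}
The difference of two cusps is torsion in $J$.
\end{theorem}

\begin{theorem}[Selberg \cite{Sel}, Abramovich \cite{Abr}]\label{gap}
The nonzero spectrum of the Laplacian on $\Gamma_1(N)\backslash\mathbb H$ lies in $[3/16,\infty)$. The gonality of $X_\C$ is at least $7\mu/800$.
\end{theorem}

\begin{theorem}[Ribet \cite{Rib}, Kato {\cite[Corollary 14.3]{Kat}}]\label{kato}
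For a prime $\ell\nmid N$, the operator $T_\ell$ is central in $\mathrm{End}_\Q(J)$. If $f$ is a newform of weight $2$ and $L(f,1)\neq0$, then $A_f(\Q)$ is finite.
\end{theorem}

\begin{theorem}[Katz, Mazur {\cite[13.7]{KM}}]\label{KM}
Let $\ell^e$ exactly divide $n$. On a component of $X(n)$ over $\C_\ell$, the points above the Gauss point of the $j$-line correspond, equivariantly under $\SL_2(\Z/n\Z)$, to the elements of $\mathbb P^1(\Z/\ell^e\Z)$.
\end{theorem}

\begin{theorem}[Lagarias, Odlyzko \cite{LO}]\label{PIT}
If $\zeta_K$ satisfies GRH and $L=\log(3|D_K|)$, then $\sum_{\Nm\p\le R}\log\Nm\p=R+O(L\sqrt R\log^2R)$ for $R\ge2$.
\end{theorem}

\subsection*{Hecke correspondences}
The group $\mathfrak D=(\Z/N\Z)^\times/\pm1$ acts on $X$ by the diamond operators $\ip b$. Let $\Gamma_m\subset X\times X$ be the image of $\tau\mapsto(m\tau,\tau)$. As divisors on $X\times X$,
\[ T_n=\sum_{e^2\mid n,\ (e,N)=1}\ip e\Gamma_{n/e^2}. \]
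These curves are defined over $\Q$ and commute with $\mathfrak D$. Each has the same degree over both factors, and $\deg\Gamma_n\le\deg T_n\le\sigma(n)$. Put $Y=N\log^4N$. For a subgroup $H\subset\mathfrak D$ let
\[ C_H=\sum_{b\in H}\ \sum_{n\le Y}\frac1n\,\ip bT_n . \]
A $\Q$-divisor $C=\sum\nu_\Gamma\Gamma$ is called \emph{admissible} if $0\le C\le C_H$. For fixed $m$, the coefficients of the curves $\ip b\Gamma_m$ in $C$ are at most $2/m$ and add up to at most $2|H|/m$. Hence
\begin{equation}\label{sums}
\deg C\ll|H|Y,\qquad \sum\nu_\Gamma^2\deg\Gamma\ll|H|\log N,\qquad \sum\nu_\Gamma^3\deg\Gamma\ll|H|.
\end{equation}

\subsection*{Heights and Green functions}
We use adelically metrized line bundles \cite{Zh93}, \cite{Zh95}, with all heights normalized over $\Q$. Let $\cL=j^*\mathcal O(1)$, with the Fubini--Study metric at infinity and the standard metrics elsewhere. Sections of $\cL^k$ are modular forms of weight $12k$. Put $\xi=\cL/\mu$ and let $\varrho_v$ be its curvature, a probability measure, at the place $v$ of $\Q$. The associated height $\xi(x)=(h(j(x))+O(1))/\mu$ is nonnegative and vanishes at the cusps, and $0\le\xi^2\le1$.

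Let $g_v$ be the symmetric Green function with $dd^cg_v(x,\cdot)=\varrho_v-\delta_x$ and $\int g_v(x,\cdot)\,d\varrho_v=0$. It metrizes $\mathcal O(x)$. For $x\ne y$, the intersection number $x\cdot y$ is the sum over $v$ of the averages of $g_v$ over the conjugates of $(x,y)$.

Identify a divisor $D$ with the class of $D-(\deg D)\infty$ in $J(\Qb)\otimes\mathbb R$. By Theorem \ref{MD} this is compatible with Hecke operators, and $\xi$ has class $0$. The Faltings--Hriljac formula for the N\'eron--Tate pairing reads
\begin{equation}\label{FH}
\ip{x,y}=-x\cdot y+\xi(x)+\xi(y)-\xi^2\qquad(x,y\in X(\Qb)).
\end{equation}
We write $\hat h(D)=\ip{D,D}$ and $u_+=\max(u,0)$.

\section{Points of low degree on $X_1(N)$}

This section proves the three theorems of the introduction. We start with the relation supplied by Kato's theorem.

\begin{lemma}\label{relation}
There are rational numbers $0\le c_n\le1/n$ with $c_1\ge0.9$ such that every divisor $Z$ on $X$ defined over $\Q$ satisfies
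\[ \Big|\sum_{n\le Y}c_n\ip{T_nZ,Z}\Big|\le N^{-3}\,\hat h(Z). \]
\end{lemma}

\begin{proof}
Put $a_n=\ip{T_nZ,Z}$, so that $|a_n|\le\sigma(n)\hat h(Z)$. By the duality between cusp forms and the Hecke algebra, $F=\sum a_nq^n$ lies in $S_2(\Gamma_1(N))$. It is a combination of forms $f(k\tau)$ with $f$ a newform and $A_f(\Q)$ infinite. By Theorem \ref{kato}, $\int_0^\infty F(iy)\,dy=0$.

Let $G(\tau)=N^{-1}\tau^{-2}F(-1/N\tau)$. On the segment $\operatorname{Im}\tau=1$, $|\operatorname{Re}\tau|\le1/2$, the bound for $a_n$ gives $G\ll N\hat h(Z)$. By the Schwarz lemma, $G(iy)\ll N\hat h(Z)e^{-2\pi y}$ for $y\ge1$. With $Y_0=N\log^2N$ we get
\[ \sum_{n\ge1}\frac{a_n}ne^{-2\pi n/Y_0}=-2\pi\int_0^{1/Y_0}F(iy)\,dy\ll Ne^{-2\pi\log^2N}\,\hat h(Z). \]
The terms with $n>Y$ are negligible. Take for $c_n$ close rational approximations to $e^{-2\pi n/Y_0}/n$.
\end{proof}

\begin{lemma}\label{green}
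There are constants $\gamma_v\ge0$, zero for finite $v\nmid N$, with $\sum\gamma_v\ll\log N$, such that the following hold.
\begin{itemize}
\item[(a)] $g_v\ge-\gamma_v$.
\item[(b)] Each $x\in X(\C_v)$ is the centre of an open disc $\{|z|<1\}\subset X$ on which $g_v(x,\cdot)\le-\log|z|+\gamma_v$, and the integral of $-\log|z|$ over this disc against $\varrho_v$ is at most $\gamma_v$.
\item[(c)] $\hat h(x)=2g\,\xi(x)+O(g\log N)$ for all $x\in X(\Qb)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\hat h$ on $X(\Qb)$ is the height of a metrized bundle of class $K_X+2\infty$. Its curvature $\theta_v$ is a positive measure of mass $2g$. At infinity it is a fixed multiple of $\sum|\omega_i|^2$ for an orthonormal basis of holomorphic differentials. At finite places it is supported on the skeleton \cite{Zh93}. A multiple of $K_X$ is supported on the cusps, so this bundle is $\Q$-isomorphic to $2g\xi$. Comparing the two metrics and evaluating at $\infty$, we see that (c) follows from
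\begin{equation}\label{pot}
\int g_v(x,\cdot)\,d\theta_v\ll g\gamma_v .
\end{equation}

\fbox{$v=\infty$}: If $x$ lies in the region $\operatorname{Im}\tau>2w$ at a cusp of width $w$, take the disc $\operatorname{Im}\tau>w$ and move $x$ to its centre by a M\"obius map. Otherwise the injectivity radius at $x$ is bounded below, and we take a hyperbolic disc of fixed small radius about $x$. Let $\chi_x$ be a fixed smooth radial probability measure on $|z|\le1/2$. Let $k_x$ be the function supported there with $dd^ck_x=\chi_x-\delta_x$, so that $0\le k_x\le-\log|z|$.

All the measures $\chi_x$, as well as $\varrho_\infty$, have bounded density with respect to the hyperbolic area and with respect to the Euclidean area in each of these discs. We have
\[ g_\infty(x,y)=k_x(y)+\int k_y\,d\chi_x-\int(k_x+k_y)\,d\varrho_\infty+\iint g_\infty\,d\chi_x\,d\chi_y . \]
The last term is the energy pairing of $\chi_x-\varrho_\infty$ and $\chi_y-\varrho_\infty$. Their hyperbolic densities are bounded in $L^2$, so this term is $O(1)$ by Theorem \ref{gap}. Hence $g_\infty(x,y)=k_x(y)+O(1)$, which gives (a) and (b). By the mean value inequality $\sum|\omega_i|^2$ has bounded Euclidean density on $|z|\le1/2$, which gives \eqref{pot}.

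\fbox{$v=\ell$}: We find a connected subset $S$ of the Berkovich curve over $\C_\ell$ which contains the support of $\varrho_\ell$ and whose complement is a disjoint union of open discs. Such a set contains the skeleton. On $S\times S$ we have
\[ 2g_\ell(x,y)=\int r(x,\cdot)\,d\varrho_\ell+\int r(y,\cdot)\,d\varrho_\ell-r(x,y)-\iint r\,d\varrho_\ell\,d\varrho_\ell, \]
where the effective resistance $r$ is at most the distance. In general, $g_\ell(x,y)$ is its value at the retractions of $x$ and $y$ to $S$, plus $-\log|z(y)|$ if $y$ lies in the same disc as $x$. Thus (a), (b) and \eqref{pot} hold with $\gamma_\ell$ the diameter of $S$. For $\ell\nmid N$, the smooth model lets us take a single point.

Suppose $\ell^e$ exactly divides $N$, with $e\ge1$. Choose $M\in\{3,4\}$ prime to $\ell$ and let $X'$ be a component of $X(n)$, where $n=\mathrm{lcm}(M,N)$. Let $S'\subset X'$ be the preimage of the ball of radius $r_0=(e+1)\log\ell$ about the Gauss point of $X(M)\cong\mathbb P^1$. The complement of this ball consists of open discs of radius $|\ell N|_\ell$, and we claim that their preimages are unions of discs.

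In a cuspidal residue class the claim follows from the Tate curve. In any other class, consider a closed disc of radius $|\pi|_\ell<|\ell N|_\ell$, with ring of integral functions $\mathcal A$. The universal curve over $\mathcal A$ is constant modulo $\pi$. So an $n$-torsion point at the centre extends to a section $Q$ with $nQ\in\hat E(\pi\mathcal A)$. By the formal logarithm, $[n]:\hat E(\pi n^{-1}\mathcal A)\to\hat E(\pi\mathcal A)$ is bijective, so $Q$ can be corrected to a torsion section. The cover therefore splits over the disc, which proves the claim.

It follows that $S'$ is connected. It is a union of lifts of paths of length $r_0$, each starting at one of the points of Theorem \ref{KM}. Call two of these points adjacent if lifts starting at them meet. By connectedness, some adjacent pair has distinct images in $\mathbb P^1(\mathbb F_\ell)$. The group $\SL_2(\Z/\ell^e\Z)$ is transitive on pairs with distinct images, so all such pairs are adjacent. Hence any two points of $S'$ are joined by at most six lifts.

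Let $S$ be the image of $S'$ under the Galois cover $X'\to X$. A finite map multiplies lengths by its local degrees, and $X(M)\to X(1)$ has degree at most $24$. So $S$ has diameter at most $144r_0$. The sum of these bounds over $\ell\mid N$ is $O(\log N)$.
\end{proof}

We turn to the geometry of $X\times X$. Let $F$ be the sum of the two fibre classes.

\begin{lemma}\label{modular}
There is an absolute $c>0$ with the following property. Let $\Gamma\subset X\times X$ be a $\Q$-irreducible curve whose degrees over the two factors are positive and at most $cN^2/\log N$. Then every geometric component of $\Gamma$ is the image of $\tau\mapsto(\tau,\alpha\tau)$ for some $\alpha\in\GL_2^+(\Q)$.
\end{lemma}

\begin{proof}
Take a prime $\ell\nmid N$ with $\ell\ll\log N$, and put $D(x)=T_\ell\Gamma(x)-\Gamma T_\ell(x)$. By Theorem \ref{kato}, $D(x)-D(x')$ is principal. For small $c$ its positive part has degree less than the gonality, so $D(x)$ does not depend on $x$. Neither composite contains a fibre, so $D(x)=0$.

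For a noncuspidal point $x$, let $f(x)$ be the number of cusps in $\Gamma(x)$, with multiplicity. Then $f$ has finite support and $(\ell+1)f(x)=\sum_{x'\in T_\ell(x)}f(x')$. Orbits under $T_\ell$ are infinite, so $f=0$ by the maximum principle. Since $T_\ell$ is unramified away from the cusps, the same argument applies to the total ramification above $x$ of the normalization of $\Gamma$. It also applies to the transpose of $\Gamma$.

Each component is therefore a finite \'etale correspondence of $\Gamma_1(N)\backslash\mathbb H$. It lifts to an automorphism of $\mathbb H$ commensurating $\SL_2(\Z)$, and these automorphisms form $\mathrm{PGL}_2^+(\Q)$.
\end{proof}

From now on we fix a small $\eta>0$ and put $A=|H|\lceil N^{1+\eta}\rceil$.

\begin{theorem}\label{ample}
If $N$ is large in terms of $\eta$ and $C$ is admissible, then $AF-2C$ is ample.
\end{theorem}

\begin{proof}
The sum of a nef class and an ample class is ample. So it suffices to show, for every $\eps>0$, that $\Gamma\cdot C\ll|H|N^{1+\eps}\,\Gamma\cdot F$ for all $\Q$-irreducible curves $\Gamma$. For fibres this is \eqref{sums}. Otherwise let $\delta$ be the larger of the two degrees of $\Gamma$.

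Suppose first that $\delta>cN^2/\log N$. Let $\Gamma^\circ$ and $C^\circ$ be the projections orthogonal to the fibre classes. Adjunction and the Hurwitz formula give $\Gamma^2\ge-2g\delta$, and likewise for the components of $C$. With \eqref{sums} we get
\[ -(\Gamma^\circ)^2\le2\delta^2+2g\delta\ll\delta^2\log N,\qquad -(C^\circ)^2\ll|H|^2N^2\log^8N . \]
Since $\Gamma\cdot C\le2\delta\deg C+\Gamma^\circ\cdot C^\circ$, the Hodge index theorem gives the claim.

In the remaining case $\Gamma$ is as in Lemma \ref{modular}, and both of its degrees equal $\delta$. If it is a component of $C$, then it contributes $\nu_\Gamma\Gamma^2\le2\delta\deg C$. Let $i_n$ be the intersection number of $\Gamma$ with the part of $T_n$ other than $\Gamma$. Replacing $\Gamma$ by its translates under $H$, we need only prove
\begin{equation}\label{goal}
\sum_{n\le Y}i_n/n\ll\delta N^{1+\eps}.
\end{equation}

\fbox{The degree of $\Gamma$}: The normalization of $\Gamma$ parametrizes $(E,P)$ and $(E',P')$ together with a cyclic isogeny $\phi:E\to E'$ of some fixed degree $m$. Choose bases in which $\phi=\mathrm{diag}(m,1)$, and write $P=(x,y)$, $P'=(x',y')$. The generic elliptic curve has full Galois image. Hence, up to signs, the pairs $(P,P')$ that occur form one orbit $O$ under the invertible matrices $\left(\begin{smallmatrix}a&b\\mc&d\end{smallmatrix}\right)$ modulo $N$, which act on $P'$ by $\left(\begin{smallmatrix}a&mb\\c&d\end{smallmatrix}\right)$.

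Let $r$ be the order of $e_N(\phi P,P')$, that is, the additive order of $mxy'-yx'$ modulo $N$. The orbit map is the restriction of the sum of the linear maps
\[ (a,b)\mapsto(ax+by,\,ax'+mby'),\qquad(c,d)\mapsto(mcx+dy,\,cx'+dy'). \]
Each has determinant $mxy'-yx'$ and entries generating $\Z/N\Z$, so each has an image of size $Nr$. A proportion $\gg N^{-\eps}$ of the matrices is invertible. Therefore $|O|\gg N^{2-\eps}r^2$. Since $\delta\mu\ge m|O|/4$, we obtain
\begin{equation}\label{deg}
\delta\gg mr^2N^{-\eps}.
\end{equation}
In particular $m\le N^3$.

\fbox{Noncuspidal points}: Distinct branches meet transversally here. So we must count the points of the normalization of $\Gamma$ together with an isogeny $\psi:E\to E'$ of degree $n$ such that $\psi P=P'$ and $\psi\notin\Q\phi$. Put $t=\hat\phi\psi+\hat\psi\phi\in\Z$ and $\Delta=4mn-t^2>0$.

For given $n$ and $t$ there are $O(\Delta^{1/2}N^\eps)$ quadruples $(E,E',\phi,\psi)$, even if $\phi$ is not assumed cyclic. To see this, write $\hat\phi\psi=e\beta$ with $\beta$ cyclic. The class number bound leaves $O(\Delta^{1/2}N^\eps/e)$ choices for $(E,\beta)$. The group $\ker(e\beta)$ has at most $\sigma(e)$ subgroups of order $n$, and one of them is $\ker\psi$. This determines the quadruple, and we sum over $e\mid mn$.

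Let $N'=N/r$. The points $rP$ and $rP'$ have order $N'$, and $e_{N'}(\phi(rP),rP')=1$. So $\phi(rP)=v\,rP'$ and $\hat\phi(rP')=v'\,rP$ for integers $0\le v,v'<N'$ depending only on $O$. It follows that
\[ (\phi-v\psi)(rP)=0,\qquad t\equiv v'+vn\pmod{N'}. \]
If $k$ is the largest divisor of $N'$ that divides $\phi-v\psi$, then the first relation leaves at most $r^2N'k$ choices for $P$. The count above, applied to $(\phi-v\psi)/k$ and $\psi$, shows that $O(\Delta^{1/2}N^\eps/k)$ quadruples have a given $k$. So each pair $(n,t)$ contributes $O(r^2N'\sqrt{mn}\,N^\eps)$.

Let $s=\gcd(v,N')$. Then $\phi$ kills a point of order $s$, so $s\mid m$ and $s\le\sqrt{mN}$. The congruence fixes $t$ modulo $s$, and for given $t$ it fixes $n$ modulo $N'/s$. The range $U\le n<2U$ therefore contributes to \eqref{goal} at most a constant times
\[ r^2N^\eps N'\sqrt{\frac mU}\Big(1+\frac{\sqrt{mU}}s\Big)\Big(1+\frac{Us}{N'}\Big)\ll r^2N^\eps mY. \]
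By \eqref{deg} this is enough.

\fbox{Cuspidal points}: Fix a pair of cusps, of widths $w$ and $w'$. Near them write $P=(x+y\tau)/N$ and $P'=(x'+y'\tau')/N$, so that $w=N/\gcd(y,N)$ and $w'=N/\gcd(y',N)$. The sheets of $T_n$ there are $\tau'=(n_1\tau+b)/n_2$, where $n_1n_2=n$, the integer $b$ is taken modulo $n_2w'$, and
\[ (n_1x-by,\ n_2y)\equiv\pm(x',y')\pmod N . \]
These congruences imply $w'\mid w\mid n_2w'$. For each sign they fix $n_2$ modulo $w$ and $n_1$ modulo $N/w$, and then $b$ modulo $w$. So the branches of type $(n_1,n_2)$ have total degree at most $2n_2w'/w\le2n_2$ over the first factor. Their degree over the second factor is $n_1w/(n_2w')$ times as large, so it is at most $2n_1$.

In the local parameters $q_1,q_2$ at the two cusps, each branch of $\Gamma$ or $T_n$ has the form $q_2^\alpha=\zeta q_1^\beta$. Distinct branches with exponents $(\alpha,\beta)$ and $(\alpha',\beta')$ meet with multiplicity $\min(\alpha\beta',\beta\alpha')$. Hence a branch of $\Gamma$ contributes to \eqref{goal} at most
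\[ 2(\alpha+\beta)\sum_{n_1n_2\le Y}\frac1{\max(n_1,n_2)}, \]
where $n_1,n_2$ lie in the prescribed classes. A dyadic box $n_i\asymp U_i$ adds to this sum
\[ \ll\frac{(1+U_1w/N)(1+U_2/w)}{\max(U_1,U_2)}\ll1 . \]
So the branch contributes $O((\alpha+\beta)\log^2N)$. The sum of $\alpha+\beta$ over all branches is $2\delta$ times the number of cusps. This proves \eqref{goal}.
\end{proof}

In the next two lemmas $C$ is admissible and $\kappa$ is a sufficiently divisible integer, which tends to infinity while all other data stay fixed. Put $k=\kappa A/\mu$. Let $V$ be the $\Q$-vector space of sections of $\cL^k\boxtimes\cL^k$ whose divisor contains $\kappa C$. For $0\ne s\in V$ put $h(s)=\sum_v\log\sup\|s\|_v$, and let $s'$ be the corresponding section of $(\cL^k\boxtimes\cL^k)(-\kappa C)$.

\begin{lemma}\label{siegel}
There is a basis $(s_i)$ of $V$ with $h(s_i)\le b_i+o(\kappa)$, where $b_i\ge0$ and
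\[ \sum b_i\ll\kappa^3Q(C),\qquad Q(C)=N^2\log N\,\big(|H|+(A/\mu)^2\deg C\big). \]
\end{lemma}

\begin{proof}
The module $\bigoplus_kH^0(X,\cL^k)$ is finite and free over $\Q[E_4^3,\Delta]$, where $\Delta$ is now the discriminant form. Fix homogeneous generators which, with their diamond translates, have integral $q$-expansions. Multiplying them by monomials in $E_4^3$ and $\Delta$ gives a basis $(u)$ of $H^0(X,\cL^k)$. Declare the $u\otimes u'$ orthonormal and let $\Lambda$ be the lattice they span. The monomials have norm at most $1$ at every place, so $h(s)\le\log|s|+o(\kappa)$ for $s\in\Lambda$.

Cauchy's estimate on $\operatorname{Im}\tau=k/(n+k)$ bounds the $n$th coefficient of $u|\ip b$ by $c_N(c+cn/k)^{12k}$, with $c$ absolute and $c_N$ independent of $k$.

Let $\Gamma=\ip b\Gamma_m$, and let $s^b(\tau_1,\tau_2)$ be $s$ with $\ip b$ applied in the second variable. Put $\partial=(2\pi i)^{-1}\partial/\partial\tau_1$. If $s$ vanishes to order at least $l$ along $\Gamma$, then $(\binom{\partial}{l}s^b)(m\tau,\tau)$ is a modular form of weight $24k+2l$ on $\Gamma_1(N)\cap\Gamma_0(mN)$. It is zero exactly when the order exceeds $l$. By the valence formula, this amounts to the vanishing of its coefficients of index $n\le(2k+l)\mu\deg\Gamma$. These coefficients are integral linear forms on $\Lambda$. By the estimate above and $\binom nl\le(en/l)^l$, the logarithms of their norms are $O((k+l)\log N)$.

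Taking all $\Gamma$ and all $l<\kappa\nu_\Gamma$, we get equations defining $V$. The covolume of $V\cap\Lambda$ is at most the product of the norms of a maximal independent set of them. By \eqref{sums} its logarithm is
\[ \ll\mu\log N\sum_\Gamma\kappa\nu_\Gamma(k+\kappa\nu_\Gamma)^2\deg\Gamma\ll\kappa^3Q(C). \]
Let the $s_i$ realize the successive minima and put $b_i=\log|s_i|\ge0$. Since $\dim V=O_N(\kappa^2)$, Minkowski's second theorem finishes the proof.
\end{proof}

\begin{lemma}\label{liouville}
Let $x,y\in X(\Qb)$ and $0<\rho\le1$. If $s'$ has multiplicity less than $\kappa\rho$ at $(x,y)$, then
\[ -\ip{Cx,y}\le h(s)/\kappa+A\,(\xi(x)+\xi(y))+\rho\max(\hat h(x),\hat h(y))+O(A\log N). \]
\end{lemma}

\begin{proof}
Put $a=\kappa A$, the degree of $\cL^k$. Metrize $\mathcal O(C)$ by the Green function $g_v(Cx',y')$, extended linearly in the first variable. Its curvature in each variable separately is nonnegative. For fixed $x'$, the Poisson--Jensen formula gives
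\[ \log\|s(x',y')\|_v=\int\log\|s(x',\cdot)\|_v\,d\varrho_v-\sum_ug_v(u,y'), \]
where $u$ runs over the $a$ zeros of $s(x',\cdot)$. These include $\kappa Cx'$. By Lemma \ref{green}(a), $\log\|s'\|_v\le\log\sup\|s\|_v+a\gamma_v$ everywhere.

On the product of the discs about $x$ and $y$ from Lemma \ref{green}(b), write $\log\|s'\|_v=\log|G(z_1,z_2)|-w$ with $G$ analytic. Among the monomials of $G$ of least total degree, let $G_{\alpha\beta}z_1^\alpha z_2^\beta$ be the one with least $\alpha$. Then $\alpha+\beta<\kappa\rho$, and $(\alpha,\beta)$ does not depend on $v$.

Since $(\alpha,\beta)$ is a vertex of the Newton polygon, $\log|G_{\alpha\beta}|+(\alpha+\beta)\log r$ is at most the mean of $\log|G|$ on $|z_1|=|z_2|=r$. (At finite places, read values at Gauss points for means.) In each variable $dd^cw\le a\varrho_v$. So by Jensen's formula and Lemma \ref{green}(b), the mean of $w$ is at most $w(0,0)+2a\gamma_v$.

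Our monomial defines a nonzero algebraic element of the line
\[ (\cL^k\boxtimes\cL^k)(-\kappa C)|_{(x,y)}\otimes\mathcal O(-\alpha x)|_x\otimes\mathcal O(-\beta y)|_y . \]
Let $r\to1$ and use the upper bound for $g_v$ in Lemma \ref{green}(b). We find that this element has logarithmic norm at most $\log\sup\|s\|_v+4a\gamma_v$ at every place above $v$. The product formula gives
\[ a\,\xi(x)+a\,\xi(y)-\kappa\,(Cx)\cdot y-\alpha\,x\cdot x-\beta\,y\cdot y\ge-h(s)-O(a\log N). \]
Finally, \eqref{FH} gives $-x\cdot x\le\hat h(x)+1$, the same for $y$, and $-\ip{Cx,y}\le(Cx)\cdot y+\deg C$.
\end{proof}

We cannot show that a small section has low multiplicity at a given point. Theorem \ref{ample} lets us show this on average.

\begin{theorem}\label{key}
Let $\Omega$ be the orbit of $x\in X(\Qb)$ under $\Gal(\Qb/\Q)\times\mathfrak D$. Let $C$ be admissible, and let $0<\rho\le1$ be rational with $\rho|\Omega|\le A/4$. Put
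\[ \beta_0=\rho\,\hat h(x)+2A\,\xi(x)+c_0A\log N \]
for a large absolute constant $c_0$. Then
\[ \sum_{y\in\Omega}\big(-\ip{Cx,y}-\beta_0\big)_+\ll\frac{Q(C)}{\rho^2|\Omega|}. \]
\end{theorem}

\begin{proof}
By Theorem \ref{ample}, $(\cL^{k/2}\boxtimes\cL^{k/2})(-\kappa C)$ has a section that vanishes at no point of $\Omega^2$. By Riemann--Roch, the sections of $\cL^{k/2}$ realize arbitrary jets of order less than $\kappa\rho$ along $\Omega$. Multiplying, we see that the $s'$ with $s\in V\otimes\Qb$ realize arbitrary jets of order less than $\kappa\rho$ along $\Omega^2$.

For $u>0$, let $\Sigma_u$ be the set of $(x',y)\in\Omega^2$ with $-\ip{Cx',y}>\beta_0+u$. The heights $\hat h$ and $\xi$ are constant on $\Omega$. By Lemma \ref{liouville}, if $b_i\le\kappa u$ then these jets of $s_i'$ vanish at every point of $\Sigma_u$. Hence
\[ \#\{i:b_i>\kappa u\}\ge\tfrac12\kappa^2\rho^2|\Sigma_u| . \]
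Integrating over $u$ and using Lemma \ref{siegel}, we get
\[ \sum_{(x',y)\in\Omega^2}\big(-\ip{Cx',y}-\beta_0\big)_+\ll Q(C)/\rho^2 . \]
The summand is invariant under the diagonal action of $\Gal(\Qb/\Q)\times\mathfrak D$, so every $x'$ makes the same contribution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Let $P\in E(K)$ have order $N$. The curve $E/\ip P$, with its subgroup $E[N]/\ip P\cong\mu_N$, gives a point $x\in X(K)$. We claim that $\xi(x)\ll\log N$.

Suppose that $\xi(x)$ exceeds a large absolute multiple of $\log N$, and write $\hat h=\hat h(x)$. By Lemma \ref{green}(c),
\[ \hat h\ge g\,\xi(x)\ge g\log N . \]
Also $j(x)\ne0,1728$, so $\mathfrak D$ acts freely on $\Omega$. Let $Z$ be the Galois orbit of $x$ and let $H$ be its stabilizer in $\mathfrak D$. Put $d_0=|Z|/|H|$, so that $|\Omega|=|\mathfrak D|d_0$ and $d_0|H|\le N^{1-\eps}$.

Take $\eta=\eps/10$ and $\rho=1/(100d_0)$. Then $\rho|\Omega|\le A/4$. Since $Ad_0=o(g)$, we have $\beta_0\le\hat h/(50d_0)$. By \eqref{sums} and $|H|\le N$, every admissible $C$ has $Q(C)\ll N^{2+3\eta}|H|^2$, and $Q(C)\ll N^{2+3\eta}|H|$ if $\deg C\le|H|$. The right side in Theorem \ref{key} is therefore $o(|H|\hat h)$ in general, and $o(\hat h)$ if $\deg C\le|H|$. Put $\Pi=\sum_{b\in H}\ip b$. We apply the theorem three times.

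\fbox{$C=\Pi-\ip1$}: The term $y=x$ gives $\ip{\Pi x,x}\ge\hat h-\beta_0-o(\hat h)\ge0.97\,\hat h$.

\fbox{$C=\Pi$}: The terms $y\in Z\setminus Hx$ give
\[ \sum_{y\in Z\setminus Hx}\ip{\Pi x,y}\ge-|Z|\beta_0-o(|H|\hat h)\ge-0.03\,|H|\hat h . \]
For $y\in Hx$ we have $\ip{\Pi x,y}=\ip{\Pi x,x}$. Also $\ip{\Pi x,Z}=|H|\ip{x,Z}$. Hence $\ip{x,Z}\ge0.94\,\hat h$.

\fbox{$C=\Pi\sum_{2\le n\le Y}c_nT_n$}: The terms $y\in Z$ give $\sum_{2\le n\le Y}c_n\ip{T_nx,Z}\ge-0.03\,\hat h$ in the same way.

Adding the last two estimates and summing over the conjugates of $x$, we obtain
\[ \sum_{n\le Y}c_n\ip{T_nZ,Z}\ge|Z|\,\hat h/2 . \]
Since $\hat h(Z)\le|Z|^2\hat h$, this contradicts Lemma \ref{relation}. So $\xi(x)\ll\log N$. An isogeny of degree $N$ changes $h(j)$ by $O(\log N)$ \cite{Paz}, and the first bound follows.

Every cusp $c$ has $\ip{x,c}=0$, so $x\cdot c\le\xi(x)\ll\log N$ by \eqref{FH}. At a prime $\p\nmid N$ the reduction of $E$ is not additive, since otherwise $\ip P$ would embed in a component group of order at most $4$. If it is multiplicative, then $x$ meets the cusps modulo $\p$ on the smooth model, and $\p$ contributes at least $d^{-1}\log\Nm\p$ to $\sum_cx\cdot c$. By Lemma \ref{green}(a), the other places contribute at least $-O(\log N)$ for each cusp. There are $O(N^{1+\eps/2})$ cusps, and $\sum_{\p\mid N}\log\Nm\p\le d\log N$. This gives the second bound.
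\end{proof}

Suppose $E(K)$ has a point of order $N$ and $\p\nmid N$ is a prime of good reduction. Then $N$ divides the number of points modulo $\p$, so by Hasse's bound
\begin{equation}\label{hasse}
\Nm\p+1\equiv a\pmod N\quad\text{for some }|a|\le2\sqrt{\Nm\p}.
\end{equation}
For $R\ge N$, only $O(R^{3/2}/N)$ integers up to $R$ can be norms satisfying \eqref{hasse}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps\le1$. Put $\delta=\eps/30$ and write $E(K)_{tors}\cong C_M\oplus C_N$ with $M\mid N$. Suppose that $N\ge B^{1+\eps/2}$ and that $N$ is large. Then $d\le N^{1-10\delta}$, and $R=N^{2-6\delta}$ is at least $B^2$. Theorem \ref{height} with $\delta$ in place of $\eps$, together with \eqref{hasse}, gives
\[ N^{2-8\delta}\le R^{1-\delta}\le\pi_1(K,R)\ll dN^{1+\delta}+R^{3/2}/N\ll N^{2-9\delta}. \]
This is false for large $N$, so $N\ll B^{1+\eps/2}$.

By the Weil pairing, $K$ contains the $M$th roots of unity. Hence $\varphi(M)\le d$, and every prime counted by $\pi_1$ divides $M$ or is $1$ modulo $M$. Thus $B^{2-2\delta}\le B^2/M+O(\log 2B)$. So $M\ll B^{2\delta}$, and $MN\ll B^{1+\eps}$.
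\end{proof}

\begin{proof}[Proof of Theorem \ref{grh}]
We may assume $\eps\le1$. By Minkowski's bound, $d\ll L$. Put $w(n)=\sum_{\Nm\p=n}\log n$, so that $w(n)\le d\log n$. Say that $N$ \emph{occurs} if some elliptic curve over $K$ has a $K$-point of order $N$.

\fbox{$N\ge L^4$}: Suppose that $N$ is large and occurs, and put $R=N^{4/3}$. Theorem \ref{PIT} gives $\sum_{n\le R}w(n)\sim R$. Theorem \ref{height} and \eqref{hasse} bound the same sum by
\[ O\big(dN^{1.01}+dR^{3/2}N^{-1}\log R\big)=o(R). \]
So every $N$ that occurs is $O(L^4)$.

\fbox{$U\le N<2U$ with $U\ge L^{1+\eps}$}: Let $U$ be large and put $R=(U/100)^2$. Again $\sum_{n\le R}w(n)\sim R$. Suppose that $N$ occurs. Since $d\ll N^{1-\eps/2}$, Theorem \ref{height} with $\eps/4$ in place of $\eps$ shows that the bad primes and the divisors of $N$ contribute $o(R)$ to this sum. All other primes of norm at most $R$ satisfy $\cos(2\pi(\Nm\p+1)/N)\ge0.99$, by \eqref{hasse}. Hence
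\[ \Big|\sum_{n\le R}w(n)e^{2\pi in/N}\Big|\ge R/2 . \]
The points $1/N$ are at least $1/(4U^2)$ apart. By the large sieve inequality \cite{MV}, the sum of the squares of these quantities over $U\le N<2U$ is
\[ \ll U^2\sum_{n\le R}w(n)^2\ll R^2d\log U . \]
So only $O(d\log U)$ integers in this range occur.

Summing over dyadic $U\ll L^4$ proves the first assertion. Each $N$ that occurs is the exponent of $O(N^\eps)$ groups $C_M\oplus C_N$, and $N\ll L^4$. Since $\eps$ is arbitrary, the bound for $\#\Phi(K)$ follows.
\end{proof}

We end with the case that remains open. Theorem \ref{height} applies to every field, but it gives a contradiction only when $E$ is known to have somewhat more than $dN$ bad primes. We obtain these from the primes of norm below $N^2$ that fail \eqref{hasse}. A field of very large discriminant may have few primes of such small norm. Even when the discriminant is small, we do not know how to exclude, under GRH, that nearly all of their norms satisfy \eqref{hasse} for one particular $N$. This is the reason for the exceptions in Theorem \ref{grh}.

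\end{document}
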